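\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\Lio}{\mathfrak{l}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
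\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{The geodesic flow of typical spaces with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on every closed connected manifold of dimension at least $1000$ and for every $\kappa\in\R$, a typical noncollapsed limit of Riemannian metrics with sectional curvature greater than $\kappa$ has ergodic geodesic flow. The flow is the one obtained on Alexandrov spaces by Kapovitch--Lytchak--Petrunin and Bru\`e--Mondino--Semola. In these dimensions the result answers, for continuous metrics, the question whether positive curvature is compatible with ergodicity. It does so on every positively curved manifold, and arbitrarily close to every positively curved metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We study the long time behaviour of geodesics under a lower curvature bound. The setting is that of compact finite dimensional Alexandrov spaces, for which we refer to \cite{BGP92,P07}.

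\smallskip

Over the regular points of an $n$-dimensional Alexandrov space $X$ the tangent cones form a Euclidean vector bundle. Its unit vectors carry the \emph{Liouville measure}, which is locally the product of $\haus^n$ and the spherical measure. A geodesic is a locally minimizing curve, and a given vector need not be the initial velocity of any geodesic. Kapovitch, Lytchak and Petrunin reduced the existence of a geodesic flow to the vanishing of the metric measure boundary, and Bru\`e, Mondino and Semola proved this vanishing.

\begin{theorem}[{\cite[Theorem 1.6]{KLP21}, \cite[Theorem 1.4]{BMS22}}]\label{thm:flow}
On an Alexandrov space without boundary, almost every unit vector is the initial velocity of an infinite geodesic, and the geodesic flow preserves the Liouville measure.
\end{theorem}

The next question is whether this flow is ergodic, that is, whether almost every geodesic is equidistributed. It is not on the round sphere, so one asks what happens for most spaces.

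\begin{definition}
Let $M$ be a closed connected smooth $n$-manifold, let $\kappa\in\R$, and consider the smooth metrics on $M$ with $\sec>\kappa$. We denote by $\mathcal M_\kappa(M)$ the set of continuous Riemannian metrics which are uniform limits of these, with the uniform topology. We denote by $\mathcal A_\kappa(M)$ the set of their $n$-dimensional compact Gromov--Hausdorff limits, with the Gromov--Hausdorff topology.
\end{definition}

Both are open subsets of complete metric spaces, hence Baire spaces. For $\mathcal A_\kappa(M)$ this follows from the continuity of the volume \cite{BGP92}. Their elements are Alexandrov spaces with curvature $\ge\kappa$, and they have no boundary by Perelman's stability theorem \cite{K07}. A property is \emph{typical} if it holds on a dense $G_\delta$ set. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\ge1000$ and let $\kappa\in\R$. Then the geodesic flow of a typical element of $\mathcal M_\kappa(M)$, and of a typical element of $\mathcal A_\kappa(M)$, is ergodic with respect to the Liouville measure.
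\end{theorem}

\begin{corollary}\label{cor:positive}
Let $n\ge1000$. Every smooth metric with $\sec\ge1$ on a closed connected $n$-manifold is a uniform limit of continuous Riemannian metrics with Alexandrov curvature $\ge1$ and ergodic geodesic flow. This applies in particular to the round sphere.
\end{corollary}

Whether a closed manifold of positive sectional curvature can have an ergodic geodesic flow is an old question, see \cite[Question 8.1.1]{BM21}. The ergodic metrics of Donnay on $S^2$ \cite{D88} and of Burns, Gedeon and Ruan on products of spheres \cite{BGR26} use negative curvature. A smooth positively curved example on $S^2$ appeared recently in \cite{Ber26}. Nonnegatively curved Alexandrov surfaces with ergodic flow are obtained by doubling ergodic convex polygons \cite{KMS86,OAI26}. We know of no earlier example with a positive lower curvature bound in dimension greater than two.

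Generic ergodicity goes back to the theorem of Oxtoby and Ulam on homeomorphisms \cite{OU41}. It has just been established for volume preserving $C^1$ diffeomorphisms by Tang and Li \cite{TL26}. Those results do not apply here, since a change of metric affects all directions at a point at once, and since the curvature bound must be kept.

\medskip

Theorem \ref{thm:main} rests on a statement about smooth metrics, which covers other curvature conditions too. To formulate it we measure the failure of ergodicity. Endow the $1$-Lipschitz curves $[0,\infty)\to X$ with the distance $\int_0^\infty e^{-t}\dist(\gamma(t),\gamma'(t))\di t$, and let $\sigma_t$ be the time shift. Regard the normalized Liouville measure as a probability $\Lio_X$ on this compact space, and set
\begin{equation}\label{eq:defe}
e_T(X):=\int W_1\Big(\frac1T\int_0^T\delta_{\sigma_t\gamma}\di t\,,\ \Lio_X\Big)\di\Lio_X(\gamma)\,,\qquad e(X):=\inf_{T>0}e_T(X)\,,
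\end{equation}
where $W_1$ is the Kantorovich distance. By the ergodic theorem and the convexity of $W_1$, the number $e(X)$ is the mean distance from $\Lio_X$ to its ergodic components. So it vanishes exactly when the flow is ergodic.

\begin{theorem}\label{thm:smooth}
Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge1000$. There are smooth metrics $g_k$ converging uniformly to $g$ with $e(M,g_k)\to0$ and with the following property. Every strict lower bound for the sectional curvature, the Ricci curvature or the curvature operator of $g$ holds for $g_k$ when $k$ is large.
\end{theorem}

The results have two limitations. First, the proof needs a large dimension. The value $1000$ comes from inequalities between exponents which we have not optimized, and low dimensions are left open. Second, the ergodic metrics of Corollary \ref{cor:positive} are only continuous, so the smooth question of \cite{BM21} is not settled in higher dimensions. Some loss of regularity is necessary for a density statement, since KAM tori survive smooth perturbations of a nondegenerate integrable metric.

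\subsection*{Outline of proof}

We perturb $g$ at random, and show that a geodesic of the new metric behaves like a random walk for long enough to become equidistributed. As in the work of Kesten and Papanicolaou on stochastic acceleration \cite{KP80}, the comparison with a random walk is valid as long as the geodesic meets only new randomness. The difficulty is that we know nothing about the recurrence of $g$, and that a perturbation may create almost periodic geodesics of its own.

The proof has three ingredients:
\begin{itemize}
\item[(1)] random metrics which keep the curvature bound and deflect geodesics, at every scale $r$, by almost $r$, see Section \ref{sec:metrics};
\item[(2)] Nash and Poincar\'e inequalities for the associated random walk, which hold whatever the dynamics between two deflections, see Section \ref{sec:diffusion};
\item[(3)] a polynomial bound for the probability of a close return, see Proposition \ref{prop:returns}.
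\end{itemize}

\subsubsection*{Curvature concentrated on spheres}
A bump of size $r$ and bounded curvature deflects a geodesic by only $r^2$. This is too little to move the geodesic off a bump it has already met. A one-sided bound leaves more room. We concentrate positive curvature on a thin layer around a small sphere. Inside the layer we can then insert time delays of either sign, varying at scale $r$, whose effect is a deflection of order $r$ up to a small factor. Different scales use different layers.

\subsubsection*{The return estimate}
We prove that a geodesic comes back within distance $r$ of a given crossing point, in at most $m$ steps, with probability at most about $m^{20}r^{400}$. Suppose that it does. We look for a deflection, at a scale $\lambda$, which was used only once. Resampling it shows that the return has conditional probability at most a high power of $r/\lambda$. If no such deflection exists at a larger scale, then there was another close return, which we call a \emph{witness} and estimate by induction. The two bounds can be multiplied only when the witness is not affected by the resampling. Section \ref{sec:returns} is mostly devoted to arranging this with a summable loss in the exponent.

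\section{Ergodicity and return maps}

In this section we deduce the results of the introduction from Theorem \ref{thm:random} below.

Given finitely many disjoint closed strictly convex balls $B_\alpha$ in $(M,g)$, let $\Sigma$ be the set of unit vectors on their boundaries which point strictly inwards. Let $\mu$ be the normalized flux of the Liouville measure through $\Sigma$. Suppose that a smooth metric agrees with $g$ outside compact subsets of the open balls, and that all its geodesics of some fixed length meet $\Sigma$. Then its return map is a $\mu$-preserving bijection of $\Sigma$, and its geodesic flow with the Liouville measure is a suspension of this map.

\begin{theorem}\label{thm:random}
Let $(M,g)$ be as in Theorem \ref{thm:smooth}. There are balls $B_\alpha$ and, for a sequence of integers $L\to\infty$, random metrics $g_\omega$ of the above kind, with return maps $T_\omega$, such that the following hold as $L\to\infty$.
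\begin{itemize}
\item[(i)] Uniformly in $\omega$, we have $g_\omega\to g$ uniformly and $\mathcal R_{g_\omega}\ge\mathcal R_g-o(1)$. Here $\mathcal R$ is the curvature operator, and tangent spaces are identified by isometries close to the identity.
\item[(ii)] The return times of $g$ and $g_\omega$ lie between two positive constants. On bounded time intervals, the $g_\omega$-geodesic issuing from $z\in\Sigma$ converges to the $g$-geodesic, uniformly in $\omega$ and $z$.
\item[(iii)] Let $\Pi_\omega$ be the projection onto the $T_\omega$-invariant functions. For every bounded measurable $u:\Sigma\to\R$,
\[
\EE\,\Big\|\Pi_\omega u-\int u\di\mu\Big\|_{L^2(\mu)}\to0\,.
\]
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:smooth}}
Let $F$ be a continuous function on the $2$-Lipschitz curves of $(M,g)$. Let $\gamma^\omega_z$ be the $g_\omega$-geodesic issuing from $z$, let $\tau_\omega(z)$ be its return time, and set
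\[
u^\omega_F(z):=\int_0^{\tau_\omega(z)}F(\sigma_t\gamma^\omega_z)\di t\,.
\]
Define $u_F$ in the same way from $g$. For almost every $z$, the $g$-geodesic is tangent to no $\partial B_\alpha$. So (ii) gives $u_F^\omega\to u_F$ in $L^2(\mu)$, uniformly in $\omega$.

The time average of $F$ along $\gamma^\omega_z$ is $\Pi_\omega u_F^\omega/\Pi_\omega u_1^\omega$. By (iii) it converges in probability to $\int u_F\di\mu/\int u_1\di\mu=\int F\di\Lio_{(M,g)}$. Apply this to a countable dense set of functions $F$. We can then choose $\omega=\omega(L)$ so that the ergodic components of $g_\omega$, and hence also their mean, converge in probability to $\Lio_{(M,g)}$. Thus $e(M,g_\omega)\to0$. The curvature bounds follow from (i).\qed

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:positive}}

\begin{lemma}\label{lem:cont}
Let $X_i$ be $n$-dimensional Alexandrov spaces without boundary and with curvature $\ge\kappa$, converging to a smooth closed $n$-manifold $Y$. Then $e_T(X_i)\to e_T(Y)$ for every $T$.
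\end{lemma}

\begin{proof}
Realize the convergence in a compact metric space. It suffices to show that every limit $\mathfrak n$ of the measures $\Lio_{X_i}$ equals $\Lio_Y$. Geodesics are quasigeodesics, noncollapsed limits of quasigeodesics in spaces without boundary are quasigeodesics, and the quasigeodesics of $Y$ are its geodesics \cite{PP96}, \cite[Section 5]{P07}. So $\mathfrak n$ is a probability on the unit tangent bundle of $Y$.

Let $r$ be small. The map $\exp_x$ is $(1+Cr^2)$-Lipschitz from the initial vectors of shortest paths of length less than $r$ onto $B_r(x)$. Hence the image of $\Lio_{X_i}\otimes n\tau^{n-1}\di\tau|_{[0,r]}$ under $(\gamma,\tau)\mapsto(\gamma(0),\gamma(\tau))$ is at least
\[
\frac{1-Cr^2}{\omega_n\haus^n(X_i)}\,(\haus^n\otimes\haus^n)|_{\{\dist<r\}}\,,
\]
where $\omega_n$ is the volume of the Euclidean unit ball. By volume convergence the same holds for $\mathfrak n$ on $Y$. There the exponential map is injective at scale $r$, with Jacobian $1+O(r^2)$. So $\mathfrak n\ge(1-Cr^2)\Lio_Y$, and we let $r\downarrow0$.
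\end{proof}

In either $\mathcal M_\kappa(M)$ or $\mathcal A_\kappa(M)$, let $\mathcal U_j$ be the interior of $\{e<1/j\}$. By Lemma \ref{lem:cont} it contains every smooth metric with $\sec>\kappa$ and $e<1/j$. These are dense by Theorem \ref{thm:smooth}. On the dense $G_\delta$ set $\bigcap_j\mathcal U_j$ we have $e=0$, which proves Theorem \ref{thm:main}.

If $\sec_g\ge1$, then $g$ is the limit of the metrics $(1-\varepsilon)g$ and so belongs to $\mathcal M_1(M)$. This gives Corollary \ref{cor:positive}.\qed

\section{Random metrics with curvature concentrated on spheres}\label{sec:metrics}

We set $d:=n-1$ and fix a small $\eta=\eta(n)>0$. Theorem \ref{thm:random} is invariant under scaling, so we may multiply $g$ by a constant.

\subsection{The balls}

\begin{lemma}\label{lem:balls}
After multiplying $g$ by a large constant, there are an integer $N\ge100$ and finitely many unit vectors $e_\alpha\in T_{o_\alpha}M$, whose base points have mutual distances greater than $10$, such that:
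\begin{itemize}
\item[(i)] the convexity radius exceeds $10^4N^2$, and in normal coordinates on $B_5(o_\alpha)$ the metric is $\eta^6$-close in $C^4$ to the Euclidean one;
\item[(ii)] every geodesic of length $N$ has a tangent vector at distance less than $\eta^5$ from some $e_\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Multiply lengths by $R\gg1$ and take $N=\lceil\log^2R\rceil$, so that (i) holds. Consider a Poisson process of unit intensity on the unit tangent bundle. Keep the points whose base point is at distance greater than $10$ from those of all the others.

Along a given geodesic of length $N$ choose $\lfloor N/30\rfloor$ disjoint balls of radius $11$. Independently, and with probability at least $c(n,\eta)>0$, each of them carries exactly one point of the process, this point being $\eta^5/2$-close to the tangent vector at the centre. So the geodesic misses all the kept points with probability at most $e^{-cN}$. Up to an error $\eta^5/2$ there are only $R^C$ geodesics of length $N$. A union bound gives (ii).
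\end{proof}

Set $B_\alpha:=\overline B_3(o_\alpha)$. On $B_\alpha$ we write $g=\di t^2+\hh_t$ in polar coordinates. We let $y\in\R^d$, $|y|<1$, be normal coordinates on the sphere of directions, centred at $e_\alpha$.

\subsection{The layers}
Let $L$ be a large power of $16$, and set
\begin{equation}\label{eq:param}
s:=2^{-L}\,,\qquad m_0:=2^{3L^{1/4}}\,,\qquad m_{l+1}:=m_l^2\,,\qquad \bar r:=m_0^{-10}\,.
\end{equation}
Then $m_{l_*}=s^{-3}$ for $l_*=\frac34\log_2L$. A \emph{scale} is a power of $2$ in $[s,\bar r]$.

The constants $C,c>0$ do not depend on $L$ or on the random variables, and those in $O(\eta)$ depend only on $n$. Terms $o(1)$ tend to zero as $L\to\infty$, uniformly in everything else. We write
\[
\Lambda\ \text{ for any quantity }L^C\,,\qquad \Lambda_0\ \text{ for any quantity }m_0^C\,.
\]
Note that $\Lambda$ is smaller than any fixed positive power of $m_0$ when $L$ is large.

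A \emph{layer} $\ell$ has a radius $t_\ell\in(1,2)$, a scale $r_\ell$ and an amplitude $\delta_\ell$. It occupies the shell $\{|t-t_\ell|\le r_\ell^2\}$ in each ball. In order of increasing radius, the layers form the groups
\[
\Gamma_0^-,\ \Gamma_1^-,\ \dots,\ \Gamma_{l_*}^-,\ \mathcal K,\ \Gamma_{l_*}^+,\ \dots,\ \Gamma_1^+,\ \Gamma_0^+\,.
\]
\begin{itemize}
\item Each of $\Gamma_0^\pm$ has $m_0^2$ layers of every scale, with amplitude $m_0^{-8}$.
\item Each other group has two layers of every scale, with amplitude $L^{-6}$.
\end{itemize}
The radii are chosen at least $m_0^{-3}$ apart from each other and from $1$ and $2$. Those outside $\Gamma_0^\pm$ are at least $L^{-2}$ apart. The layers in $\mathcal K$ are called \emph{kick layers}. They will produce the equidistribution, while the other groups serve to control returns. We have
\begin{equation}\label{eq:budget}
\sum_\ell\sqrt{\delta_\ell}=o(1)\,.
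\end{equation}

Fix a smooth $\beta\ge0$ supported in $(-1,1)$ with integral $1$. Fix a smooth $\zeta$ on $\R^d$, equal to $1$ on $B_{2d}$ and supported in $B_{3d}$. For every $\alpha$, every $\ell$, and every $k\in\mathbb Z^d$ with $|r_\ell k|\le1/2$, let $\omega_{\alpha,\ell,k}$ be uniformly distributed in the unit ball of $\R^d$. All these \emph{variables} are independent. On $B_\alpha$ put
\begin{equation}\label{eq:lapse}
\Theta:=1+\sum_{\ell,k}\delta_\ell\,\beta\Big(\frac{t-t_\ell}{r_\ell^2}\Big)\,\zeta\Big(\frac y{r_\ell}-k\Big)\ \omega_{\alpha,\ell,k}\cdot\Big(\frac y{r_\ell}-k\Big)\,.
\end{equation}
On a layer of scale $r$ and amplitude $\delta$,
\begin{equation}\label{eq:lapsebounds}
|\Theta-1|\le C\delta\,,\qquad|\partial_y\Theta|\le\frac{C\delta}r\,,\qquad|\partial_t\Theta|+|\partial_y^2\Theta|\le\frac{C\delta}{r^2}\,.
\end{equation}
By \eqref{eq:budget} there is a smooth function $w(t)$, supported in $(1/2,5/2)$, with
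\begin{equation}\label{eq:crease}
|w|+|w'|=o(1)\,,\qquad w''\le o(1)\,,\qquad w''\le-\sqrt{\delta_\ell}\,r_\ell^{-2}\ \text{ on each layer }\ell\,.
\end{equation}
To obtain it, integrate twice a sum of negative bumps of mass $C\sqrt{\delta_\ell}$, and cut off outside $[1,2]$. Finally we define
\begin{equation}\label{eq:metric}
g_\omega:=\Theta^2\di t^2+\hat\hh_t\,,\qquad\hat\hh_t:=e^{2w(t)}\hh_t\,,
\end{equation}
on each ball, and $g_\omega:=g$ elsewhere.

\begin{lemma}\label{lem:curv}
Theorem \ref{thm:random}\,(i) holds.
\end{lemma}

\begin{proof}
Uniform convergence is clear. Let $S:=\frac12\partial_t\hat\hh_t$. The spheres $\{t=\mathrm{const}\}$ have second fundamental form $S/\Theta$. By the Gauss, Codazzi and Riccati equations, the tangential, mixed and radial blocks of the curvature operator are, in this order and up to the sign of the second,
\[
\mathcal R_{\hat\hh_t}-\frac{S\wedge S}{\Theta^2}\,,\qquad \di^\nabla\Big(\frac S\Theta\Big)\,,\qquad-\frac{\partial_tS-S^2}{\Theta^2}+\frac{\partial_t\Theta}{\Theta^3}\,S-\frac{\nabla^2\Theta}\Theta\,.
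\]
Here $\nabla$ is the connection of $\hat\hh_t$.

Outside the layers $\Theta=1$, and these blocks differ from those of $g$ by $o(1)$, apart from the term $-w''\ge-o(1)$ in the radial block. On a layer, use \eqref{eq:lapsebounds} and \eqref{eq:crease}. The tangential block changes by $o(1)$, the mixed block changes by at most $o(1)+C\delta/r$, and the radial block increases by at least $\sqrt\delta/(2r^2)$. We conclude with the inequality $C\delta r^{-1}ab\le\frac12\sqrt\delta\,r^{-2}a^2+C\delta^{3/2}b^2$.
\end{proof}

\subsection{Geodesics of the random metrics}

\begin{lemma}\label{lem:passage}
Consider the passage of a $g_\omega$-geodesic through $B_\alpha$.
\begin{itemize}
\item[(i)] It is $o(1)$-close, in position and velocity, to the $g$-geodesic with the same initial vector.
\item[(ii)] Its intersection with a layer of scale $r$ is contained in two balls of radius $Cr$.
\end{itemize}
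\end{lemma}

\begin{proof}
Parametrize by arclength $\tau$. Let $V:=\Theta\dot t$ be the radial velocity and $\xi:=\hat\hh_t(\dot y,\cdot)$ the tangential momentum. In any chart of the sphere,
\[
\dot V=\Theta^{-1}S(\dot y,\dot y)-V\,\dot y\cdot\partial_y\log\Theta\,,\qquad
\dot\xi=\tfrac12\partial_y\hat\hh_t(\dot y,\dot y)+V^2\partial_y\log\Theta\,.
\]
Since $S\ge c\,\hat\hh_t$, we have $\dot V>0$ whenever $V=0$. So $V$ changes sign at most once, and $\int|V|\di\tau\le Cr^2$ over the time spent in a layer of scale $r$. By \eqref{eq:lapsebounds}, the terms containing $\partial_y\Theta$ have total integral at most $C\sum_\ell\delta_\ell r_\ell=o(1)$. The other terms of the system for $(t,y,V,\xi)$ differ from those of $g$ by $o(1)$. Gronwall's inequality gives (i).

The times spent in the layer with $V\ge0$ form an interval, say $[0,\tau_0]$. On it $\dot V\ge c-C|V|/r$, hence $V(\tau)\ge c\tau-Cr$. Integrating gives $Cr^2\ge c\tau_0^2/2-Cr\tau_0$, so $\tau_0\le Cr$. The times with $V\le0$ are treated by reversing the geodesic.
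\end{proof}

Lemmas \ref{lem:balls} and \ref{lem:passage}\,(i) give Theorem \ref{thm:random}\,(ii).

Let $Z_0$ have law $\mu$ and be independent of $\omega$, and let $Z_i:=T_\omega^iZ_0$ for $i\in\mathbb Z$. The law of $(\omega,Z_i)$ does not depend on $i$. The geodesic arc $\gamma_i$ from $Z_i$ to $Z_{i+1}$ is called \emph{step $i$}. It consists of one passage through a ball and a flight outside the balls, and its length lies between $4$ and $2N$.

If a step crosses $\{t=1\}$ outwards inside the chart $y$, its \emph{size} is the value of $|(y,\xi)|$ at that point. Otherwise its size is infinite. We call a step
\[
\text{\emph{radial} if its size is }\le\eta\,,\qquad\text{\emph{good} if it is }\le\eta^2\,,\qquad\text{\emph{core} if it is }\le\eta^4\,.
\]
The inward half of a radial step lies on the opposite side of the ball, where $\Theta=1$. So these notions depend only on the initial vector, and not on $\omega$. We write $\cC_\alpha\subset\Sigma$ for the initial vectors of core steps in $B_\alpha$, and $\cC:=\bigcup_\alpha\cC_\alpha$. The \emph{crossing point} of a radial step on a layer $\ell$ is the point where it crosses $\{t=t_\ell\}$ outwards.

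Lemmas \ref{lem:balls} and \ref{lem:passage}\,(i) imply the following, even if $\omega$ is changed from one step to the next:
\begin{itemize}
\item[(P1)] among any $N$ consecutive steps there is a core step;
\item[(P2)] two distinct steps whose indices differ by at most $10^3N$ take place in different balls.
\end{itemize}

To \emph{resample} some layers means to replace their variables by new independent ones. We denote the result by $\omega'$. In the next lemma and in its consequences, $\Lambda$ must be replaced by $\Lambda_0$ when a layer of $\Gamma_0^\pm$ is involved.

\begin{lemma}\label{lem:kick}
Fix $\omega$.
\begin{itemize}
\item[(a)] Take two layers in a ball and Borel sets $Y_1,Y_2\subset\R^d$. The radial steps whose crossing points have $y$-coordinates in $Y_1$ and $Y_2$ respectively have $\mu$-measure at most $\Lambda|Y_1||Y_2|$.
\item[(b)] Fix the initial vector of a radial step, and resample one or two layers of scale $r$. Then $(y,\xi)$ changes by $o(r)$ on $1\le t\le2$. If one layer is resampled, the crossing point on any later layer has density at most $\Lambda r^{-d}$.
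\item[(c)] If two layers of scale $r$ are resampled and $z$ is radial, then $T_{\omega'}z$ has density at most $\Lambda r^{-2d}$ with respect to $\mu$. Let $G_0(z)$ be the value of $(y,\xi)$ at $t=2$ when the variables of the two layers vanish. The law of $(y,\xi)$ at $t=2$ is at least $\Lambda^{-1}$ times the uniform probability on a ball of radius $r/\Lambda$ centred at $G_0(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $1\le t\le2$ we use $t$ as time. Then $(y,\xi)$ solves Hamilton's equations for the Hamiltonian
\[
-\Theta\,\big(1-\hat\hh_t^{-1}(\xi,\xi)\big)^{1/2}\,.
\]
No $t$-derivative of the metric appears in these equations. Their flow preserves $\di y\di\xi$, which corresponds to a constant multiple of $\mu$. By \eqref{eq:lapsebounds},
\[
\int_1^2\sup_y\big(|\partial_y\Theta|+|\partial_y^2\Theta|\big)\di t\le C\sum_\ell\delta_\ell=o(1)\,.
\]
Consider solutions with $|(y,\xi)|\le10\eta$ at some time. Along them $|(y,\xi)|$ changes by at most a factor $2$, up to $o(1)$. In the linearized system the block $\partial_\xi(\di y/\di t)$ is $t^{-2}I+O(\eta)$, and the norms of the other three blocks have integral $O(\eta)$. So the flow from $t_1$ to $t_2$ has differential
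\begin{equation}\label{eq:twist}
\begin{pmatrix}I+O(\eta)&b\,(I+O(\eta))\\O(\eta)&I+O(\eta)\end{pmatrix},\qquad b:=\int_{t_1}^{t_2}t^{-2}\di t\,.
\end{equation}
Between two layers $b\ge\Lambda^{-1}$, and $\bar r/b=o(1)$. For fixed $y(t_1)$, the map $\xi(t_1)\mapsto y(t_2)$ is therefore injective with Jacobian at least $\Lambda^{-1}$. This proves (a).

Consider a layer of scale $r$ and amplitude $\delta$. At most $C$ of its variables affect the step. The derivative of $(y,\xi)$ just after the layer with respect to each of them is $(O(\delta r^2),O(\delta r))$. This gives the first part of (b). We can thus choose $k$ such that $\zeta(y/r-k)=1$ throughout the crossing, for all values of the resampled variables. By \eqref{eq:lapse}, the derivative with respect to this \emph{principal} variable is
\begin{equation}\label{eq:kick}
\big(O(\delta r^2),\ \delta r\,(I+O(\eta))\big)\,.
\end{equation}
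By \eqref{eq:twist} and \eqref{eq:kick}, the later crossing point is an injective function of the principal variable, with Jacobian at least $c(b\delta r)^d$. This proves (b).

For (c), consider $(y/(b\delta r),\xi/(\delta r))$ just after the second layer, as a function of the two principal variables. Its differential is
\[
\begin{pmatrix}I&0\\I&I\end{pmatrix}+O(\eta)\,,
\]
so it is uniformly bi-Lipschitz. The rest of the step preserves the measure, which gives the upper bound. With probability at least $c$, the remaining relevant variables are smaller than a small constant. In that case the image contains a ball of fixed radius around the value taken when all the variables vanish. The flow up to $t=2$ is bi-Lipschitz by \eqref{eq:twist}, and the lower bound follows.
\end{proof}

\begin{remark}[Time reversal]\label{rm:reverse}
Everything above holds for $T_\omega^{-1}$, if the size is measured at $t=2$ and the groups $\Gamma_l^-$ and $\Gamma_l^+$ are exchanged. So each statement below has a \emph{reversed} version with the same proof. The two notions of size differ by at most a factor $2$, up to $o(1)$. In particular a step of size at most $2\eta^3$ is good in both senses.
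\end{remark}

\section{Diffusion via resampling}\label{sec:diffusion}

\subsection{The resampled orbit}
A step \emph{reads} a variable if it meets the support of the corresponding product $\beta\zeta$ in \eqref{eq:lapse}. Changing variables which it does not read leaves the step unchanged. By Lemma \ref{lem:passage}\,(ii), every step reads at most $C$ variables of each layer.

\begin{definition}
Two steps \emph{share} a layer if they read a common variable of it. Let step $i$ be radial, and let $\ell$ be a layer of scale $r$. A step $j\ne i$ \emph{marks} $\ell$ (for step $i$) if it meets $\ell$ within distance $C_1r$ of the crossing point of step $i$. The constant $C_1$ is fixed so that, when the two steps share $\ell$, this distance is at most $(C_1-1)r$.
\end{definition}

Fix $J$, a set $I\subset[0,J]$, a collection of layers, and a function $\chi:\Sigma\to[0,1]$. The \emph{resampled orbit} $\tilde Z_i$ starts at $Z_0$ and is defined as follows. Step $i$ uses the metric $g_\omega$, except that for $i\in I$, with probability $\chi(\tilde Z_i)$, it uses $g_{\omega'}$. Here $\omega'$ is obtained by resampling the given layers, independently each time.

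\begin{lemma}\label{lem:swap}
Let $\mathcal F$ be the set of sequences $(\gamma_0,\dots,\gamma_J)$ in which no step $i\in I$ with $\chi>0$ shares one of the given layers with another step of the sequence. The laws of the true and of the resampled sequence of steps agree on $\mathcal F$.
\end{lemma}

\begin{proof}
Use independent uniform numbers to decide when to resample. Fix these numbers and $Z_0$. For each step selected for resampling, exchange the variables of the given layers which it reads with their new copies. On $\mathcal F$ these variables are read by no other step. So the exchange turns a true orbit in $\mathcal F$ into the same sequence of curves as a resampled orbit, and conversely. The exchange is a bijection which is piecewise a permutation of independent identically distributed coordinates. Hence it preserves the measure.
\end{proof}

\begin{remark}\label{rm:own}
Suppose that layers of scale $r$ are resampled at a single radial step. Suppose also that the resampled step shares a layer of scale $2r$ with an earlier step. By Lemma \ref{lem:kick}\,(b), this earlier step marks that layer for the \emph{true} step. The latter event depends only on $(\omega,Z_0)$.
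\end{remark}

\subsection{Nash and Poincar\'e inequalities}
Fix $\omega$ and a scale $r$. Let $\EE'$ be the expectation over the resampling of the two kick layers of scale $r$. Set
\[
Pf:=\chi\,\EE'[f\circ T_{\omega'}]+(1-\chi)\,f\circ T_\omega\,,\qquad\cD(f):=\int\big(P(f^2)-(Pf)^2\big)\di\mu\,.
\]
We use two choices of $\chi$. One is $\chi\equiv1$. The other is a fixed smooth function $\chi_0$ of the size, equal to $1$ for size $\le\eta^3$ and to $0$ for size $\ge2\eta^3$.

\begin{lemma}\label{lem:local}
For both choices of $\chi$, for $f\in L^2(\mu)$ and for $r\le R\le\eta^4$,
\begin{equation}\label{eq:localnash}
\int_{\cC}(Pf)^2\di\mu\le\Lambda\frac{R^2}{r^2}\,\cD(f)+CR^{-2d}\|f\|_1^2\,.
\end{equation}
Moreover there are constants $c_\alpha$ with
\begin{equation}\label{eq:localpoinc}
\int_{\cC_\alpha}|Pf-c_\alpha|^2\di\mu\le\Lambda r^{-2}\,\cD(f)\,.
\end{equation}
\end{lemma}

\begin{proof}
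In a fixed ball, let $h(y,\xi)$ be the value of $f$ at the end of the step which crosses $\{t=2\}$ at $(y,\xi)$. It does not depend on the variables. Where $\chi(z)=1$, the integrand of $\cD(f)$ is the variance of $h$ under the law in Lemma \ref{lem:kick}\,(c). The image of $\{\text{size}\le\eta^3\}$ under $G_0$ contains the ball $B_{\eta^3/4}\subset\R^{2d}$. So, for some $\varepsilon\ge r/\Lambda$,
\[
\int_{B_{\eta^3/4}}\operatorname{Var}_{B_\varepsilon(x)}(h)\di x\le\Lambda\,\cD(f)\,.
\]
This bounds the $L^2$ increments of $h$ under translations shorter than $\varepsilon/2$. Splitting a longer translation into such pieces, we get
\[
\int_U|h(x+x')-h(x)|^2\di x\le\Lambda\frac{R^2}{r^2}\,\cD(f)\qquad\text{for }|x'|\le6R\,,\quad U:=B_{3\eta^4}\,.
\]
Comparing $h$ with its averages on balls of radius $R$ bounds $\int_Uh^2$ by the right hand side of \eqref{eq:localnash}. Taking $R=\eta^4$ bounds the variance of $h$ on $U$ by the right hand side of \eqref{eq:localpoinc}. Core steps cross $\{t=2\}$ in $U$ for every $\omega'$. Both claims now follow from Jensen's inequality.
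\end{proof}

The next proof follows the scheme of Nash \cite{N58}.

\begin{lemma}\label{lem:nash}
Let $\chi=\chi_0$, and let $v$ be an integer with $m_0^{1/20}\le v\le1/r$. If $\cZ\subset\Sigma$ satisfies $\mu(\cZ)\le a$ with $a\ge s^{2d}$, then
\[
\sup P^{2v}1_{\cZ}\le\Lambda\,a\,r^{-2d}\,v^{-d/2}\,.
\]
\end{lemma}

\begin{proof}
The reversed Lemma \ref{lem:kick}\,(b) gives $|\chi_0\circ T_{\omega'}^{-1}-\chi_0\circ T_\omega^{-1}|\le Cr$. Hence $\int Pf\di\mu\le(1+Cr)\int f\di\mu$ for $f\ge0$. So the powers $P^i$, $i\le3v$, are uniformly bounded on $L^1$ and on $L^2$.

Set $f_i:=P^i1_{\cZ}$ and $e_i:=(1+Cr)^{-i}\|f_i\|_2^2$. Then $\cD(f_i)\le C(e_i-e_{i+1})$. By (P1), every $f\ge0$ satisfies
\begin{equation}\label{eq:cover}
P^Nf\le\sum_{j<N}P^j\big(1_{\cC}\,P^{N-j}f\big)\,.
\end{equation}
Together with \eqref{eq:localnash}, this gives
\[
e_{i+N}\le Q\,(e_i-e_{i+N})+B\,,\qquad Q:=\Lambda R^2/r^2\,,\quad B:=CR^{-2d}a^2\,.
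\]
Equivalently, $e_{i+N}-B\le\frac Q{1+Q}(e_i-B)$. Choose $R$ so that $Q=v/L^2$. This is allowed, since then $r\le R\le\sqrt r$. We obtain $e_v\le B+e^{-cL^2}\le2B$. Therefore
\[
\|f_i\|_2\le\Lambda\,a\,(r\sqrt v)^{-d}\qquad\text{for }v\le i\le2v\,.
\]
On $\cC$ we have $Pf\le\Lambda r^{-d}\|f\|_2$ by Lemma \ref{lem:kick}\,(c). A last application of \eqref{eq:cover} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:poinc}
Let $\chi\equiv1$, so that $P$ preserves $\mu$. If $u$ has mean zero, then
\[
\Big\|\frac1j\sum_{i<j}P^iu\Big\|_2\le\Lambda\,r^{-1}j^{-1/2}\,\|u\|_2\,.
\]
\end{lemma}

\begin{proof}
For $f\in L^2$, set $\varepsilon^2:=\Lambda r^{-2}\cD(f)+\|f-Pf\|_2^2$. Let $\tilde Z_i$ be the stationary Markov chain with operator $P$. Then $f(\tilde Z_{i+1})-f(\tilde Z_i)$ has $L^2$ norm at most $\varepsilon$. By \eqref{eq:localpoinc}, $\|f-c_\alpha\|_{L^2(\cC_\alpha)}\le2\varepsilon$.

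Let $O_\alpha$ be the set of unit vectors whose $g$-geodesic of length $N$ has a tangent vector at distance less than $\eta^5$ from $e_\alpha$. These open sets cover the connected unit tangent bundle. Suppose that $O_\alpha$ meets $O_{\alpha'}$ with $\alpha\ne\alpha'$. After possibly exchanging the indices, there is an open subset of $\cC_\alpha$, independent of $L$, from which the chain always reaches $\cC_{\alpha'}$ within $N$ steps. Hence $|c_\alpha-c_{\alpha'}|\le C\varepsilon$. By connectedness this holds for all pairs. By (P1), $f$ is then within $C\varepsilon$ of a constant in $L^2(\mu)$.

Apply this to $f=\frac1j\sum_{i<j}P^iu$. It has mean zero, and satisfies $\|f-Pf\|_2\le2\|u\|_2/j$ and $\cD(f)=\|f\|_2^2-\|Pf\|_2^2\le4\|u\|_2^2/j$.
\end{proof}

We record the form in which these estimates will be used.

\begin{proposition}\label{prop:witness}
Let $\cE$ be an event depending only on $\gamma_0,\dots,\gamma_J$, and let $0\le j<i\le J$. Let an event $W$ (the \emph{witness}) and a set $\cZ\subset\Sigma$ (the \emph{target}) depend only on $(\omega,Z_0)$, with $\mu(\cZ)\le a$. Assume that, for the resampled orbit specified below, $\cE$ implies both $W$ and $\tilde Z_i\in\cZ$.
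\begin{itemize}
\item[(i)] Suppose that, on $\cE$, step $j$ is radial and shares neither of two given layers of scale $r$ with another step. Resample these layers at step $j$. Then
\[
\PP(\cE)\le\PP(W)\,\min\{1,\Lambda\,a\,r^{-2d}\}\,.
\]
\item[(ii)] Let $v,r,a$ be as in Lemma \ref{lem:nash}, with $j+2v<i$. Suppose that, on $\cE$, no step in $(j,j+2v]$ with $\chi_0>0$ shares a kick layer of scale $r$ with another step. Resample these layers at these steps, with $\chi=\chi_0$. Then
\[
\PP(\cE)\le\PP(W)\,\Lambda\,a\,r^{-2d}\,v^{-d/2}\,.
\]
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:swap}, $\cE$ has the same probability for the resampled orbit. Condition on $(\omega,Z_0)$. The steps after the last resampling preserve $\mu$, so we may apply Lemma \ref{lem:kick}\,(c) or Lemma \ref{lem:nash} to a preimage of $\cZ$.
\end{proof}

\section{Equidistribution}

We now state the return estimate. Its proof is postponed to Section \ref{sec:returns}.

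\begin{proposition}[Return estimate]\label{prop:returns}
There are a number $A\le2^{CL^{1/2}}$ and exponents $p_l\in[400,450]$, $0\le l\le l_*$, with the following property. For every $l$ and every layer $\ell$ of scale $r$ lying between the groups $\Gamma_l^-$ and $\Gamma_l^+$,
\begin{equation}\label{eq:returns}
\PP\big(\text{step }0\text{ is good and }\ell\text{ is marked by a step in }[-m_l,0)\big)\le A\,m_l^{20}\,r^{p_l}\,.
\end{equation}
The reversed estimate, for the steps in $(0,m_l]$, holds too.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:random} given Proposition \ref{prop:returns}}
Only (iii) remains to be proved. Let $m:=m_{l_*}=s^{-3}$, and consider the steps in $[0,m]$.

\medskip

\textbf{Step 1.} We claim that, with probability $1-o(1)$, no two of these steps share a kick layer of scale $s$.

Let $r:=s^{1/4}$. By Proposition \ref{prop:returns}, the probability that some core step shares a kick layer of scale $r$ with another step is at most
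\[
CAm^{21}r^{400}=CAs^{37}=o(1)\,.
\]
Exclude this event, and suppose that steps $i<i'$ share a kick layer of scale $s$. By (P1) and (P2) there is a core step $j$ with $i<j<i'$.

By Lemma \ref{lem:passage}\,(ii), step $i'$ meets one of four balls of radius $Cs$ determined by step $i$. The initial vectors of the steps meeting such a ball have measure at most $Cs^d$. Indeed, each of these steps spends time at least $cs$ over the doubled ball, which has volume at most $Cs^{d+1}$. Apply Proposition \ref{prop:witness}\,(i) to the kick layers of scale $r$ at step $j$, with the trivial witness. Summing over $(i,j,i')$ gives the bound
\[
\Lambda\,m^3s^dr^{-2d}=\Lambda\,s^{d/2-9}=o(1)\,.
\]

\medskip

\textbf{Step 2.} Let $u$ be bounded with mean zero. Resample the kick layers of scale $s$ at every step, with $\chi\equiv1$. By Step 1 and Lemma \ref{lem:swap}, the true and the resampled orbit are at distance $o(1)$ in total variation. Given $\omega$, the resampled orbit is a stationary Markov chain with operator $P$. Hence, by Lemma \ref{lem:poinc},
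\begin{align*}
\EE\|\Pi_\omega u\|_2^2&\le\EE\Big|\frac1m\sum_{i<m}u(Z_i)\Big|^2
\le o(1)+\frac2{m^2}\sum_{j=1}^m\EE\Big|\Big\langle u,\sum_{i<j}P^iu\Big\rangle\Big|\\
&\le o(1)+\Lambda\,s^{-1}m^{-1/2}\,\|u\|_2^2\,.
\end{align*}
The last term is $\Lambda s^{1/2}\|u\|_2^2=o(1)$.\qed

\section{Control of the returns}\label{sec:returns}

This section proves Proposition \ref{prop:returns}. We first reduce the marking of one layer to the simultaneous marking of several layers placed before it. We then treat times up to $m_0$, and finally show how to square the time.

\subsection{Reduction to simultaneous returns}

\begin{lemma}\label{lem:guard}
Let $\ell$ be a layer of scale $r$, and let the group $\Gamma_l^-$ lie before it. Let $E$ be an event depending only on $\gamma_0,\dots,\gamma_{i-1}$. Let $p\le500$ and $Y\ge\bar r^{-p}$. Assume that, for every scale $\lambda\ge r$,
\[
\PP\big(E,\ i\text{ is good, each layer of scale }\lambda\text{ in }\Gamma_l^-\text{ is marked by a step in }[0,i)\big)\le Y\lambda^p\,.
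\]
Then
\[
\PP\big(E,\ i\text{ is good, }\ell\text{ is marked by a step in }[0,i)\big)\le\Lambda\,i\,Y\,r^p\,,
\]
with $\Lambda_0$ in place of $\Lambda$ if $l=0$.
\end{lemma}

\begin{proof}
If step $i$ shares every layer of scale $r$ in $\Gamma_l^-$ with an earlier step, the assumption applies directly. Otherwise, let $\lambda\ge r$ be the largest scale at which some layer of $\Gamma_l^-$ is not shared with an earlier step. Fix $\lambda$ and this layer, for which there are at most $\Lambda$ choices. Resample it at step $i$ and use Lemma \ref{lem:swap}.

If $\lambda<\bar r$, then all the layers of scale $2\lambda$ in $\Gamma_l^-$ are marked for the true orbit, by Remark \ref{rm:own}. Together with $E$ and the goodness of $i$, this is an event depending only on $(\omega,Z_0)$, of probability at most $Y(2\lambda)^p$. If $\lambda=\bar r$, the same bound is at least $1$.

Given $(\omega,Z_0)$, the layer $\ell$ can be marked only if the resampled crossing point lies in one of $2i$ balls of radius $Cr$. By Lemma \ref{lem:kick}\,(b) this has probability at most $\Lambda i(r/\lambda)^d$. Since $p\le d$, the product of the two bounds is at most $\Lambda iYr^p$.
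\end{proof}

\subsection{Short times}
Let step $i$ have size at most $3\eta^2$. A step $j\ne i$ is an \emph{$r$-twin} of $i$ if it marks two layers of scale $r$ in $\Gamma_0^-\cup\Gamma_0^+$.

A twin is radial, or its reverse is radial. Indeed, the chord joining the two crossing points of step $i$ has length at least $m_0^{-3}$, and its direction is within $C\eta^2$ of $e_\alpha$. The twin passes within $Cr\le Cm_0^{-10}$ of both ends of the chord. Its velocity in normal coordinates is constant up to $C\eta^6+o(1)$, so it or its reverse has size at most $C\eta^2\le\eta$.

Lemmas \ref{lem:passage}\,(ii) and \ref{lem:kick}\,(a) therefore give the following. Fix $\omega$ and one step. Then
\begin{equation}\label{eq:twinvol}
\mu\big(\text{steps which are $r$-twins of it, or of which it is an $r$-twin}\big)\le\Lambda_0\,r^{2d}\,.
\end{equation}

\begin{lemma}\label{lem:twin}
For $0<|j|\le m_0$ and every scale $r$,
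\[
\PP(j\text{ is an $r$-twin of }0)\le2^{CL^{1/2}}r^{450}\,.
\]
\end{lemma}

\begin{proof}
By (P2) the probability vanishes for $|j|\le10^3N$. Let $10^3N<J\le m_0$. Assume that it is at most $Br^p$ for all $|j|\le2J/3$ and all scales $r$, where $p\le500$ and $B\ge\bar r^{-500}$. Fix a scale $\rho$, and let $\cE$ be the event that one of the steps $0$ and $J$ is a $\rho$-twin of the other. We claim that
\begin{equation}\label{eq:twinstep}
\PP(\cE)\le\Lambda_0\,B\,(\rho/\theta)^p\,,\qquad\theta:=\rho^{12N/J}\,.
\end{equation}
The lemma follows by iterating the claim, starting from $p=500$ and multiplying the range of $|j|$ by $3/2$ each time. The exponent loses in total a fraction at most $36/1000$. There are at most $2\log_2m_0$ iterations, so the constant is at most $2^{CL^{1/2}}$.

To prove the claim, consider the core steps in $[J/3,2J/3]$. There are at least $J/(4N)$ of them. For each such step $i$, let $r_i$ be the smallest scale $\ge\rho$ at which $i$ has a twin in $[0,J]$, and let $r_i:=2\bar r$ if there is none.

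There are three consecutive core steps $i_-<i<i_+$ in this interval with
\[
r_{i_-}\ge\theta r_i\qquad\text{and}\qquad r_{i_+}\ge\theta r_i\,.
\]
Otherwise, start from the median core step and move repeatedly to a neighbour whose value is smaller by a factor $\theta$. The direction of motion never changes, so we make more than $J/(12N)$ moves. We then reach a value smaller than $\rho$, which is impossible.

Fix these three steps, their values, and an $r_i$-twin $i'$ of $i$ if there is one. There are at most $\Lambda_0$ choices. The witness is the event that $i'$ is an $r_i$-twin of $i$. Since $|i-i'|\le2J/3$, it has probability at most $Br_i^p$. If there is no twin, we take the trivial witness, and the bound still holds.

Suppose first that $i'<i$, or that there is no twin. If $r_{i_+}=\rho$, then $r_i\le\rho/\theta$ and the witness alone gives \eqref{eq:twinstep}. Otherwise $i_+$ has no twin in $[0,J]$ at the scale $r:=r_{i_+}/2\ge\theta r_i/2$. So each other step marks at most one layer of scale $r$ in $\Gamma_0^-\cup\Gamma_0^+$. There are $2m_0^2$ such layers, hence two of them are not shared. Fix these two and resample them at step $i_+$.

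The witness precedes this step. The target is the set \eqref{eq:twinvol} determined by step $0$, at scale $\rho$. Proposition \ref{prop:witness}\,(i) gives the bound
\[
Br_i^p\,\min\Big\{1,\Lambda_0\Big(\frac\rho{\theta r_i}\Big)^{2d}\Big\}\le\Lambda_0\,B\,(\rho/\theta)^p\,.
\]
If $i'>i$, we argue in the same way in reversed time. We resample at step $i_-$, and the target is determined by step $J$.
\end{proof}

Suppose that the $m_0^2$ layers of scale $\lambda$ in $\Gamma_0^-$ are all marked by the preceding $m_0$ steps. Then one of these steps is a $\lambda$-twin. So Lemmas \ref{lem:guard} and \ref{lem:twin} give \eqref{eq:returns} for $l=0$, with $p_0=450$ and some $A\le2^{CL^{1/2}}$. The reversed estimate follows in the same way from $\Gamma_0^+$. We may assume that $A\ge\bar r^{-450}$.

\subsection{Squaring the time}
Assume \eqref{eq:returns} and its reversal for some $l<l_*$. Write $m:=m_l$, $p:=p_l$ and $J:=m^2$. We prove \eqref{eq:returns} for $l+1$, with the same $A$ and with
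\begin{equation}\label{eq:exponent}
p_{l+1}:=p\,\Big(1-\frac1{k_*}\Big)\,,\qquad k_*:=\Big\lfloor\frac{\log m}{8\log L}\Big\rfloor\,.
\end{equation}
The reversed estimate follows by symmetry. The sum of $1/k_*$ over all $l$ is at most $CL^{-1/4}\log L=o(1)$. So the exponents stay above $400$, and this will complete the proof of Proposition \ref{prop:returns}.

\medskip

\textbf{Step 1.} We set up a closed inequality. Fix a scale $\rho$. From now on we consider only steps in $[0,J]$ and scales $\ge\rho$. Let $E_i$ be the event that no good step $j<i$ has a kick layer of scale $\rho$ marked by an earlier step.

Let $X\ge\bar r^{-p}$ be the least number such that
\begin{equation}\label{eq:defX}
\PP\big(E_i,\ i\text{ is good, }\ell\text{ is marked by an earlier step}\big)\le Xr_\ell^p
\end{equation}
for all $i\le J$ and all layers $\ell$ between $\Gamma_{l+1}^-$ and $\Gamma_{l+1}^+$. Let $\cE=\cE(i,\lambda)$ be the event that $E_i$ holds, that $i$ is good, and that both layers of scale $\lambda$ in $\Gamma_{l+1}^-$ are marked by earlier steps. Set $\theta:=\rho^{1/k_*}$. We claim that
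\begin{equation}\label{eq:claim}
\PP(\cE)\le\Lambda\,\big(m^{-3}X+A\,m^{32}\,\theta^{-p}\big)\,\lambda^p\,.
\end{equation}

Given the claim, Lemma \ref{lem:guard} yields $X\le\Lambda m^{-1}X+\Lambda Am^{34}\theta^{-p}$. Hence $X\le\Lambda Am^{34}\theta^{-p}$. Looking at the first step which violates the condition defining $E_J$, we get $\PP(E_J^c)\le2JX\rho^p$. So, for a layer $\ell$ of scale $\rho$ between $\Gamma_{l+1}^-$ and $\Gamma_{l+1}^+$,
\[
\PP\big(J\text{ is good, }\ell\text{ is marked by a step in }[0,J)\big)\le(2J+1)X\rho^p\le A\,J^{20}\rho^{p_{l+1}}\,.
\]
By stationarity this is \eqref{eq:returns} for $l+1$. It remains to prove \eqref{eq:claim}.

\medskip

\textbf{Step 2.} We make some reductions. Let $K$ be the power of $2$ with $m^{4/p}\le K<2m^{4/p}$, and set $v:=K^8$. Then $m_0^{1/20}\le v\le m^{1/2}$. Since $d\ge2p$, we have
\begin{equation}\label{eq:K}
mK^{-p}\le m^{-3}\,,\qquad mJ^2K^{p-2d}\le m^{-3}\,.
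\end{equation}
If $\lambda>\bar r/v$, the right hand side of \eqref{eq:claim} exceeds $1$. So we assume $\lambda\le\bar r/v$.

The part of $\cE$ on which one of the two layers is marked by a step in $[i-m,i)$ has probability at most $2Am^{20}\lambda^p$, by \eqref{eq:returns}. We discard it. On the rest, $i>m$ and both layers are marked by steps before $i-m$. By Lemmas \ref{lem:passage}\,(ii) and \ref{lem:kick}\,(a), this forces $Z_i$ into a set $\cZ$ with
\begin{equation}\label{eq:target}
\mu(\cZ)\le a:=\Lambda J^2\lambda^{2d}\,.
\end{equation}
This set depends only on $\omega$ and on the steps before $i-m$. It is the target in all the applications of Proposition \ref{prop:witness} below. In them we resample only steps in $[i-m,i)$, and ``another step'' means a step in $[0,i]$.

Set $r':=\max\{\rho,\lambda/K\}$. Suppose that a step $j\in[i-m,i)$ with $\chi_0>0$ shares a kick layer of scale $r'$ with another step.
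\begin{itemize}
\item If the other step is later, the reversed \eqref{eq:returns} bounds the probability by $2Am^{21}\lambda^p$.
\item If it is earlier, then $E_i$ forces $r'>\rho$, so $r'=\lambda/K$. By \eqref{eq:defX} and \eqref{eq:K}, the probability is at most $2mX(\lambda/K)^p\le2m^{-3}X\lambda^p$.
\end{itemize}
We discard these events too.

Let $\mathcal J$ be the set of core steps in $[i-m,i-2v)$. For $j\in\mathcal J$, let $o_j$ be the smallest scale at which $j$ shares a kick layer with an earlier step. Let $b_j$ be the smallest scale at which $j$ shares a kick layer with a step in $(j,i]$. If there is no such scale, the value is $2\bar r$. Steps 3 to 5 treat three cases which cover all the possibilities.

\medskip

\textbf{Step 3.} Suppose that $o_j\le2K\lambda$ for some $j\in\mathcal J$. Fix $j$. The witness is the event that $E_j$ holds, that $j$ is good, and that a kick layer of $j$ of scale at most $2K\lambda$ is marked by an earlier step. By \eqref{eq:defX} it has probability at most $CX(K\lambda)^p$.

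By Step 2, we may apply Proposition \ref{prop:witness}\,(ii) at the scale $r'$ to the steps in $(j,j+2v]$. Note that $vr'\le v\lambda\le1$. Summing over $j$, this case has probability at most
\[
m\cdot CX(K\lambda)^p\cdot\Lambda J^2K^{2d}v^{-d/2}=\Lambda\,mJ^2K^{p-2d}X\lambda^p\le\Lambda\,m^{-3}X\lambda^p\,.
\]

\medskip

\textbf{Step 4.} Suppose that $2K\lambda<o_j\le b_j$ for some $j\in\mathcal J$. Fix $j$ and the value $r$ of $o_j$. Step $j$ shares its kick layers of scale $r/2$ with no other step, and we resample them.

If $r\le\bar r$, the witness is the event that $E_j$ holds, that $j$ is good, and that a kick layer of scale $r$ is marked by an earlier step in the true orbit. This is a valid witness by Remark \ref{rm:own}, and it has probability at most $2Xr^p$. If $r=2\bar r$, we take the trivial witness, and the same bound holds. By Proposition \ref{prop:witness}\,(i), this case has probability at most
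\[
m\sum_{r>2K\lambda}Xr^p\cdot\Lambda J^2(\lambda/r)^{2d}\le\Lambda\,mJ^2K^{p-2d}X\lambda^p\le\Lambda\,m^{-3}X\lambda^p\,.
\]

\medskip

\textbf{Step 5.} In the remaining case, $b_j<o_j$ for every $j\in\mathcal J$. For each $j$ choose a kick variable of scale $b_j$ which is read by $j$ and by a step in $(j,i]$. No step before $j$ reads it, because $b_j<o_j$. So the chosen variables are all distinct.

For $0\le k\le k_*$ set
\[
q_k:=mL^{-2k}\,,\qquad I_k:=[i-q_k,\,i-q_{k+1})\,,\qquad\beta_k:=\max_{j\in\mathcal J\cap I_k}b_j\,.
\]
Since $q_{k_*+1}\ge m^{3/4}L^{-2}>2v$, each $I_k$ contains at least $q_k/(2N)$ elements of $\mathcal J$. On the other hand, the steps in $[i-q_{k+1},i]$ read at most $CLq_{k+1}=Cq_k/L$ kick variables. So one of the variables chosen in $I_k$ is read again before the end of $I_k$. Therefore the following event $W_k$ occurs:
\begin{quote}
some core step of $I_k$ shares a kick layer of scale at most $\beta_k$ with a later step of $I_k$.
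\end{quote}
For a fixed value of $\beta_k$, the reversed \eqref{eq:returns} gives $\PP(W_k)\le CAm^{21}\beta_k^p$.

All the $\beta_k$ lie in $[\rho,1]$, and $\theta^{k_*}=\rho$. So there is $k<k_*$ with $\beta_{k+1}\ge\theta\beta_k$. Fix $k$, the two values, and a step $j\in\mathcal J\cap I_{k+1}$ with $b_j=\beta_{k+1}$. There are at most $\Lambda m$ choices.

If $\beta_{k+1}=\rho$, then $\beta_k\le\lambda/\theta$, and we use only the bound for $\PP(W_k)$. Otherwise, step $j$ shares its kick layers of scale $\beta_{k+1}/2$ with no other step. We then apply Proposition \ref{prop:witness}\,(i) with the witness $W_k$, which precedes step $j$. In either situation we obtain the bound
\[
CAm^{21}\beta_k^p\,\min\Big\{1,\Lambda J^2\Big(\frac\lambda{\theta\beta_k}\Big)^{2d}\Big\}\le\Lambda\,A\,m^{25}\,(\lambda/\theta)^p\,.
\]
Summing over the choices, this case has probability at most $\Lambda Am^{26}\theta^{-p}\lambda^p$.

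\medskip

Steps 2 to 5 prove \eqref{eq:claim}, and with it Proposition \ref{prop:returns}.\qed

\end{document}
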